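\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\1{{\bf 1}}\def\m{\mathfrak m}\def\p{\mathfrak p}\def\n{\mathfrak n}
\def\d{\partial}\def\w{\omega}
\def\hV{\widehat V}\def\hR{\widehat R}\def\hF{\widehat F}
\def\hG{\widehat G}\def\hS{\widehat S}
\def\leq{\leqslant}\def\geq{\geqslant}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\begin{center}
{\large Associated varieties of quasi-lisse vertex algebras\\ and symplectic singularities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the normalization of the associated variety of any quasi-lisse conformal vertex superalgebra has symplectic singularities. The same holds for the closure of each symplectic leaf. The proof locates the vectors $L_{-2}^N\1$ in the Li filtration: for a conical quasi-lisse algebra that is not lisse, their depth is asymptotic to $N$. We also show that a finitely strongly generated conical vertex algebra is $C_2$-cofinite if and only if this depth exceeds $N$ for some $N$.
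\end{abstract}

\section{Introduction}

To a vertex algebra $V$, Zhu \cite{Zhu96} attached the Poisson algebra $R_V=V/C_2(V)$, where $C_2(V)$ is spanned by the vectors $a_{(-2)}b$. Its reduced spectrum $X_V$ is the \emph{associated variety} of $V$ \cite{Ar12}. A finitely strongly generated vertex algebra is \emph{lisse} if $\dim X_V=0$, and \emph{quasi-lisse} if $X_V$ has finitely many symplectic leaves \cite{ArK18}.

The best understood examples are the simple affine vertex algebras $L_k(\mathfrak g)$. At admissible levels the variety is the closure of a nilpotent orbit \cite{Ar15}. At other levels further orbit closures occur \cite{AM18}, and so do closures of sheets \cite{AM17}. Jiang and Song \cite{JS24} completed the list for $sl_3$. Shan, Yan and Zhao \cite{SYZ25,SYZ26} conjectured a formula in simply-laced types, and Adamovi\'c, Dai and Sun \cite{ADS26} found all the levels at which $L_k(\mathfrak g)$ is quasi-lisse.

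Behind these computations lies a general question: which Poisson varieties are associated varieties? In the quasi-lisse case physics suggests a strong restriction. Beem and Rastelli \cite{BR18} conjectured that the associated variety of the vertex algebra of a four-dimensional $\mathcal N=2$ superconformal theory is its Higgs branch; see also \cite{Ar17}. Higgs branches are expected to have symplectic singularities in the sense of Beauville \cite{Be00}. To our knowledge, this property of $X_V$ has been checked only in families where $X_V$ was first identified. These include nilpotent orbit closures and their Slodowy slices \cite{Hi91,Pa91}, chiral algebras of class $\mathcal S$ in type $A$ \cite{Ar18,Bel23}, and symmetric powers of the plane \cite{AKM23}.

Our first main result establishes it in general (see Theorem \ref{tsymp}).

\begin{theorem}\label{main1}
Let $V$ be a quasi-lisse vertex superalgebra with a conformal vector. Then the normalization of the closure of every symplectic leaf of $X_V$ has symplectic singularities. In particular, the normalization of $X_V$ has symplectic, hence rational Gorenstein, singularities.
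\end{theorem}

We do not assume that $V$ is simple, self-dual or positively graded. The normalization is needed: at the admissible levels of $G_2$ with denominator $2$, the associated variety is the non-normal closure of the orbit $\widetilde A_1$ \cite{Ar15,LS88}.

A variety with symplectic singularities has finitely many leaves \cite{Ka06}, but the converse fails. The cone over a smooth plane curve of degree $d\geq4$ has two leaves, and its singularity is not rational. Its bracket even has weight $-1$, as in a $C_2$-algebra, if the coordinates are given weight $-1/(d-3)$. A positive grading on $V$ gives no immediate control on the weights of a transversal slice, so such cones have to be excluded as slices.

Call $V$ \emph{conical} if $V=\bigoplus_{n\in\frac12\Z_{\geq0}}V_n$ under $L_0$ and $V_0=\C\1$.

\begin{cor}\label{main2}
Let $V$ be conical and quasi-lisse. Then every symplectic leaf of $X_V$ has finite fundamental group, and the normalization of its closure is a conical symplectic variety. As $V$ varies, only countably many isomorphism classes of such normalizations occur.
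\end{cor}

Our second main result concerns the Li filtration $F^\bullet V$ (see Theorem \ref{tdepth}). Let $\ell_N$ be the largest $p$ with $L_{-2}^N\1\in F^pV$, and put $\ell_N=\infty$ if this vector is zero. Arakawa and Kawasetsu \cite{ArK18} showed that $\ell_N\geq1$ for large $N$ when $V$ is quasi-lisse.

\begin{theorem}\label{main3}
Let $V$ be conical and finitely strongly generated.
\begin{enumerate}
\item $V$ is lisse if and only if $\ell_N>N$ for some $N$. In that case $\ell_N\geq 2N-o(N)$.
\item If $V$ is quasi-lisse and not lisse, then $\lim_{N\to\infty}\ell_N/N=1$.
\end{enumerate}
\end{theorem}

Part (2) agrees with the expectation that the stress tensor has $R$-charge one \cite{BR18}. For $L_k(sl_3)$ at non-critical level, the list in \cite{JS24} now falls into three cases. The integrable levels satisfy (1), the other admissible levels satisfy (2), and $\ell_N=0$ for all $N$ at the remaining levels.

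As in \cite{JS24}, we must draw geometric conclusions from relations that cannot be written down. We split off a $\beta\gamma$ system at a point of $X_V$. What remains is a slice algebra with its own grading, in which the conformal vector has weight $2$. Comparing this weight with the depth gives the lower bound in Theorem \ref{main3}(2). That bound forces a positive weight on every two-dimensional slice, which makes the slice Kleinian. Flenner's extension theorem takes care of the remaining strata.

The splitting is a chiral version of the product decompositions of Kaledin \cite{Ka06} and Losev \cite{Lo10}. The idea of factoring out free fields is due to Goddard and Schwimmer \cite{GS88}, and its use at points of a Higgs branch to Beem, Meneghelli and Rastelli \cite{BMR19}.

We make no claim about the singularities of $X_V$ when $V$ is not quasi-lisse. We also do not know whether the condition $\ell_N/N\to1$ implies that $V$ is quasi-lisse.

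Section 2 collects notation and known results, and Section 3 constructs the slice algebras. Theorem \ref{main3} is proved in Section 4. Theorem \ref{main1} and Corollary \ref{main2} are proved in Section 5.

\section{Preliminaries}

\subsection{$C_2$-algebras and associated varieties}

Throughout, $V$ is a finitely strongly generated vertex superalgebra over $\C$ with conformal vector $\w$. We write $L_n=\w_{(n+1)}$, $\d=L_{-1}$, and $a^N=a_{(-1)}^N\1$. Commutators are supercommutators, and $\pm$ denotes the Koszul sign. We use the identities
\begin{align}
[a_{(m)},b_{(n)}]&=\sum_{j\geq0}\binom mj(a_{(j)}b)_{(m+n-j)},\label{ecomm}\\
(a_{(l)}b)_{(n)}&=\sum_{j\geq0}(-1)^j\binom lj\big(a_{(l-j)}b_{(n+j)}\mp(-1)^lb_{(l+n-j)}a_{(j)}\big),\label{eiter}
\end{align}
and the following consequences of skew-symmetry:
\begin{equation}\label{eskew}
a_{(0)}\w\in\d V,\qquad a_{(1)}\w\in L_0a+\d V.
\end{equation}

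Put $R=R_V$, and let $\bar a$ be the class of $a$ in $R$. Then $\bar a\bar b=\overline{a_{(-1)}b}$ and $\{\bar a,\bar b\}=\overline{a_{(0)}b}$. We call an ideal of $R$ \emph{Poisson} if it is stable under $\{\bar b,\cdot\}$ for every even $b$. The nilradical contains the odd part of $R$ and is Poisson. The operator $L_0$ induces a derivation $E$ of $R$ with
\begin{equation}\label{eweight}
E\{f,g\}=\{Ef,g\}+\{f,Eg\}-\{f,g\}.
\end{equation}

\begin{lem}\label{lleaves}
Let $V$ be quasi-lisse. The leaves of $X_V$ are smooth locally closed subvarieties, and the zero set of a Poisson ideal is a union of leaves. The ideal of each leaf closure is $E$-stable, and $\bar\w$ is nilpotent.
\end{lem}

\begin{proof}
The first two assertions are in \cite[\S3]{BG03}, where the leaf closures are identified with the irreducible components of the loci on which the bracket has bounded rank. By \eqref{eweight} these loci are defined by $E$-stable ideals, so the same is true of their components. By \eqref{eskew}, $\bar\w$ is Poisson central, hence constant on each leaf. Since $E\bar\w=2\bar\w$, the constant is zero; compare \cite{ArK18}.
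\end{proof}

\subsection{Filtrations}

A \emph{monomial} is a vector $a^1_{(-n_1-1)}\cdots a^r_{(-n_r-1)}\1$ with $a^i\in V$ and $n_i\geq0$. Its \emph{depth} is $\sum n_i$. Suppose that a number $|a|\in[0,1]$ is attached to each $a\in V$. The \emph{degree} of the monomial is then $\sum(n_i+|a^i|)$. Let $\mathcal F^p$ be the span of the monomials of degree at least $p$.

\begin{lem}\label{lfilt}
Let $\gamma\in\{0,1\}$. Assume that for all $a,b\in V$ and $n\geq0$, the vector $a_{(n)}b$ is a linear combination of vectors $\d^je$ with $|e|+j\geq|a|+|b|-n-1+\gamma$. Then
\[
\mathcal F^p{}_{(n)}\mathcal F^q\subset\mathcal F^{p+q-n-1}\quad(n\in\Z),\qquad
\mathcal F^p{}_{(n)}\mathcal F^q\subset\mathcal F^{p+q-n-1+\gamma}\quad(n\geq0).
\]
\end{lem}

\begin{proof}
For $m<0$, the operator $a_{(m)}$ raises the degree by $|a|-m-1$ by definition. For $m\geq0$, it raises the degree by at least $|a|-m-1+\gamma$. This follows by induction on the length of the monomial acted on, using \eqref{ecomm} and the fact that $(\d^je)_{(s)}$ is a multiple of $e_{(s-j)}$. The assertion for the modes of a monomial then follows from \eqref{eiter}, by induction on its length.
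\end{proof}

We use this lemma in two situations.

\smallskip
(a) For $0\leq c<1$, put $|\w|=c$ and $|a|=0$ for $a\neq\w$. The hypothesis holds with $\gamma=1$, by \eqref{eskew} and the Virasoro relations. We denote the filtration by $F_c$. For $c=0$ it is the Li filtration $F$ \cite{Li05}, with $F^1=C_2(V)$.

The associated graded space $S_c=\gr_{F_c}V$ is a supercommutative differential algebra. It is generated by the image of $R$ and by the class $T$ of $\w$ in degree $c$. Its homogeneous components are finitely generated $R$-modules. For even $b$, the operator $b_{(0)}$ induces a derivation of $S_c$, which kills $T$ by \eqref{eskew}.

\smallskip
(b) For $y\in X_V$, let $\m\subset V$ be the preimage of the maximal ideal $\bar\m$ of $y$. Put $|a|=\frac12$ for $a\in\m$ and $|a|=0$ otherwise. The hypothesis holds trivially with $\gamma=0$. We denote the filtration by $G$.

Here $G^{1/2}=\m$. The space $\gr_GV$ is a $\frac12\Z_{\geq0}$-graded vertex superalgebra, strongly generated by $G^{1/2}/G^1=\bar\m/\bar\m^2$. In particular each $G^d$ has finite codimension.

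\smallskip
We also use a standard fact about supercommutative differential $\Q$-algebras: the nilradical is a differential ideal, and if $ab$ is nilpotent then so is $a\,\d^jb$ for every $j$.

\subsection{Symplectic singularities}

A normal variety $Y$ has \emph{symplectic singularities} if its smooth locus carries a symplectic form whose pull-back extends regularly to a resolution of $Y$. Such singularities are rational and Gorenstein \cite{Be00}. We need the following two results.

\begin{theorem}[\cite{Fl88}]\label{tflenner}
If the singular locus of a normal variety has codimension at least $4$, then every regular $2$-form on the smooth locus extends to any resolution.
\end{theorem}

\begin{theorem}[\cite{Fl81,Wa83}]\label{tFW}
Let $B=\bigoplus_{j\geq0}B_j$ be a finitely generated normal domain of dimension two with $B_0=\C$. If its canonical module is concentrated in positive degrees, then $B$ has rational singularities.
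\end{theorem}

\section{Transversal slices of vertex algebras}

In this section we fix a point $y\in X_V$.

\subsection{Completions}

Put $\hV=\varprojlim V/G^d$, and let $\hR$ be the completion of $R$ at $y$. A hat on a filtration denotes its closure in $\hV$. By Lemma \ref{lfilt}, all the products $a_{(n)}b$ extend continuously to $\hV$. They need not vanish for large $n$. However, $a_{(-n-1)}\hV\subset\hG^n$ for every $a$. So the sums in \eqref{ecomm}, \eqref{eiter} and in skew-symmetry converge uniformly, and these identities remain valid in $\hV$.

\begin{lem}\label{lAR}
The associated graded algebra $\hS_c$ of $\hV$ with respect to $\hF_c$ is $\hR\otimes_RS_c$.
\end{lem}

\begin{proof}
Fix $p$, and put $M=V/F_c^{>p}$ and $M'=F_c^p/F_c^{>p}$. We must show that $G$ induces the $\bar\m$-adic topology on $M'$. Clearly $\bar\m^kM'$ lies in the image of $G^{k/2}$.

Choose an integer $q>p$. Let $\mathcal A$ be the algebra of operators on $M$ generated by all $b_{(-n-1)}$, $n\geq0$. Give $b_{(-n-1)}$ the order $n$. A product of total order at least $q$ vanishes on $M$. By \eqref{ecomm}, taking a commutator with a generator of $\mathcal A$ raises the order by at least one.

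Choose strong generators $a^i\in\m$. The operators $a^i_{(-n-1)}$ generate a finite-dimensional nilpotent Lie superalgebra $\n$, and $M$ is a finitely generated $U(\n_{\bar0})$-module. Let $I$ be the augmentation ideal of $U(\n_{\bar0})$. The remark on commutators gives
\begin{equation}\label{eAI}
\mathcal A\,I^kM\subset I^{k-q}M.
\end{equation}

For $b\in\m$, \eqref{eiter} shows that $b_{(-1)}$ is the sum of an element of $\n U(\n)$ and an element of $\mathcal A$ that raises the Li filtration by one. A monomial of large $G$-degree and of depth less than $q$ contains many such operators $b_{(-1)}$. Expand them all. Each non-zero term has fewer than $q$ factors that raise the Li filtration, so it contains a long run of consecutive factors from $\n$. Since $\n$ is nilpotent, the PBW theorem puts such a run in a high power of $I$ times $U(\n)$. By \eqref{eAI}, the image of $G^d$ therefore lies in any given $I^kM$ once $d$ is large.

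Ideals in the enveloping algebra of a finite-dimensional nilpotent Lie algebra have the Artin--Rees property \cite[\S4.2]{MR01}. Hence, for every $k$ and for $k'$ large, $I^{k'}M\cap M'\subset I^kM'\subset\bar\m^kM'$.
\end{proof}

\subsection{A Darboux theorem}

Let $2s$ be the dimension of the leaf through $y$. Choose even elements $\phi^1,\dots,\phi^{2s}\in\m$ whose Hamiltonian vector fields form a basis of the tangent space to this leaf at $y$. The matrix $\Omega^{ij}=\{\bar\phi^i,\bar\phi^j\}(y)$ is invertible. Put $u_j=\sum_l\phi^l(\Omega^{-1})_{lj}$ and
\[
x_{j,n}=(u_j)_{(-n-1)},\qquad p_{j,n}=\phi^j_{(n)}\qquad(n\geq0).
\]

\begin{prop}\label{pdarboux}
After adding elements of $\hG^1$ to the $\phi^i$, we have $\phi^i_{(n)}\phi^j=\delta_{n0}\Omega^{ij}\1$ in $\hV$ for all $n\geq0$.
\end{prop}

\begin{proof}
We use $\lambda$-brackets and give the formal variables $\lambda,\mu$ degree one. Suppose that $[\phi^i{}_\lambda\phi^j]-\Omega^{ij}\1\in V[\lambda]$ has $G$-degree at least $e$. This holds for $e=\frac12$. We will change the $\phi^i$ by elements of $G^{e+1/2}$ so that it holds for $e+\frac12$. The proposition then follows by passing to the limit.

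Let $A^{ij}(\lambda)\in(\gr_GV)[\lambda]$ be the degree $e$ part of the error. Skew-symmetry and the Jacobi identity give
\begin{gather}
A^{ij}(\lambda)=-A^{ji}(-\lambda-\d),\label{eA1}\\
[\phi^i{}_\lambda A^{jk}(\mu)]-[A^{ij}(\lambda)_{\lambda+\mu}\phi^k]=[\phi^j{}_\mu A^{ik}(\lambda)].\label{eA2}
\end{gather}
On $\gr_GV$ the operators $x_{j,n}$, $p_{j,n}$ satisfy the canonical commutation relations, and the $p_{j,n}$ are locally nilpotent. So $\mathcal N=\sum x_{j,n}p_{j,n}$ is diagonalizable with eigenvalues in $\Z_{\geq0}$, and it commutes with $\d$. Each $\mathcal N$-eigencomponent of $A$ satisfies \eqref{eA1} and \eqref{eA2}. We treat the component of eigenvalue $m$, and still call it $A$.

For $P(\mu)=\sum P_n\mu^n$, put $\langle P\rangle_j=\sum n!\,x_{j,n}P_n$. Then $\d\langle P\rangle_j=\langle(\d+\mu)P\rangle_j$, and $\sum_j\langle[\phi^j{}_\mu v]\rangle_j=\mathcal Nv$. Define $\psi^k=\sum_j\langle A^{jk}(\mu)\rangle_j$, which has degree $e+\frac12$. Using \eqref{eA1}, we find
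\begin{align*}
[\phi^i{}_\lambda\psi^k]&=A^{ik}(\lambda)+\sum_j\big\langle[\phi^i{}_\lambda A^{jk}(\mu)]\big\rangle_j,\\
[\psi^i{}_\lambda\phi^k]&=A^{ik}(\lambda)-\sum_j\big\langle[A^{ij}(\lambda)_{\lambda+\mu}\phi^k]\big\rangle_j.
\end{align*}
By \eqref{eA2}, their sum is $(m+2)A^{ik}(\lambda)$. For each $m$, subtract an even lift of $\psi^k/(m+2)$ from $\phi^k$. This removes the error of degree $e$. The terms quadratic in $\psi$ have degree at least $2e\geq e+\frac12$.
\end{proof}

The formula for $\psi^k$ is the usual homotopy for the variational complex; see \cite{BDK09}.

\subsection{The slice algebra and its grading}

From now on the $\phi^i$ are as in Proposition \ref{pdarboux}. The \emph{slice algebra} $V'\subset\hV$ is the joint kernel of the $p_{j,n}$. By \eqref{ecomm}, it is closed under all products, and its modes commute with those of the $\phi^i$. Let $R'$ be its image in $\hR$.

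\begin{prop}\label{pslice}
Let $V$ be quasi-lisse. There are an even element $\tau\in V'$ and elements $w_1,\dots,w_m\in V'$ with the following properties.
\begin{enumerate}
\item $\hR=R'[[\bar u_1,\dots,\bar u_{2s}]]$, and every Poisson ideal of $\hR$ is generated by its intersection with $R'$. The $\bar w_i$ generate the maximal ideal of $R'$, and they vanish on the leaf through $y$.
\item $\tau\equiv\w$ modulo $\hF^1$, and $\tau_{(0)}=\d$ on $V'$.
\item $V'$ is the product of the topological generalized eigenspaces $V'_\alpha$ of $D=\tau_{(1)}$. We call $\alpha\in\C$ the \emph{weight}. The $n$-th product maps $V'_\alpha\times V'_\beta$ to $V'_{\alpha+\beta-n-1}$. The element $\tau$ has weight $2$, and each $w_i$ has a weight $\delta_i$.
\item $D$ induces a derivation of $R'$. It preserves the maximal ideal, and also the intersection of $R'$ with any $E$-stable Poisson ideal of $\hR$.
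\item $V'_\alpha\cap\hF^p$ lies in the closed span of the monomials in the $w_i$ that have weight $\alpha$ and depth at least $p$.
\end{enumerate}
\end{prop}

\begin{proof}
In multi-index notation, put
\[
\Pi=\sum_\nu\frac{(-1)^{|\nu|}}{\nu!}\,x^\nu p^\nu .
\]
The operator $x_{j,n}$ raises $G$ by $n+\frac12$ and $F$ by $n$, and $p_{j,n}$ lowers them by at most the same amounts. So the series converges, and $\Pi$ preserves $\hG$ and $\hF$. The canonical commutation relations show that $\Pi$ is a projection onto $V'$, that $\Pi x_{j,n}=0$, and that
\[
v=\sum_\nu x^\nu\,\Pi p^\nu v/\nu!\qquad(v\in\hV).
\]
Modulo $\hF^1$, this is the Taylor expansion in the $\bar u_j$, with $\{\bar\phi^j,\cdot\}=\d/\d\bar u_j$. This gives the first two assertions of (1).

Choose $w_i\in V'$, each of definite parity, whose classes generate the maximal ideal of $R'$. They Poisson commute with the $\bar\phi^j$, so they are constant on the leaf, and the constant is zero. The spaces $\hF^p$ and $\hG^d$ are topologically spanned by monomials in the $u_j$ and the $w_i$ of the corresponding degrees. Applying $\Pi$, we obtain:
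\begin{equation}\label{espan}
\text{$V'\cap\hF^p$ and $V'\cap\hG^d$ are topologically spanned by such monomials in the $w_i$.}
\end{equation}

Put $\w'=\Pi\w$. We have $p_{j,0}\w\in\d\hV$ by \eqref{eskew}, and $x_{j,n}\hV\subset\hF^1$ for $n\geq1$. Hence $\w'\equiv\w$ modulo $\hF^1$.

For $v\in V'$ and $a\in\hV$, \eqref{eiter} gives $\Pi\big((x_{j,n}a)_{(l)}v\big)=0$. Therefore $\w'_{(l)}v=\Pi(\w_{(l)}v)$. In particular, on $V'$ we have $\w'_{(0)}=\d$ and $D:=\w'_{(1)}=\Pi L_0$. By \eqref{ecomm},
\begin{equation}\label{eD}
[D,a_{(n)}]=(Da)_{(n)}-(n+1)a_{(n)}\qquad(a\in V').
\end{equation}

The value of $D\bar w_i$ at $y$ is $(E\bar w_i)(y)$. It is zero, because $E$ is tangent to the leaf by Lemma \ref{lleaves} and $\bar w_i$ vanishes on the leaf. By \eqref{espan} and \eqref{eD}, $D$ preserves $V'\cap\hG^d$ and $V'\cap\hF^p$. Since $D=\Pi E$ on $R'$, we get (4).

The quotients $V'/(V'\cap\hG^d)$ are finite-dimensional. Let $V'_\alpha$ be the inverse limit of their generalized $\alpha$-eigenspaces. Then $V'=\prod_\alpha V'_\alpha$, and \eqref{eD} gives the rule for products. We may choose the $w_i$ homogeneous. Then (5) follows from \eqref{espan}.

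Finally, let $\tau$ be the component of $\w'$ of weight $2$. We have $D\w'\equiv\Pi L_0\w=2\w'$ modulo $\hF^1$, so $\tau\equiv\w'$ modulo $\hF^1$. The operators $\w'_{(0)}=\d$ and $\w'_{(1)}=D$ change the weight by $1$ and by $0$. Hence they are equal to $\tau_{(0)}$ and $\tau_{(1)}$. This proves (2) and (3).
\end{proof}

Put $\delta=\max(1,\operatorname{Re}\delta_1,\dots,\operatorname{Re}\delta_m)$. Consider a monomial in the $w_i$ of weight $2N$ and depth $p$. If $K$ of its factors have $\operatorname{Re}\delta_i>0$, then
\begin{equation}\label{ecount}
2N\leq p+K\delta .
\end{equation}

\section{Powers of the conformal vector}

\subsection{The lower bound}

In this subsection $V$ is quasi-lisse. For $0\leq c<1$, let $Z_c\subset X_V$ be the zero set of the ideal
\[
\mathfrak a_c=\{f\in R\mid fT^N=0\text{ in $S_c$ for some }N\}.
\]
This ideal is Poisson, so $Z_c$ is a union of leaves. By Lemma \ref{lAR}, $y\notin Z_c$ if and only if $T$ is nilpotent in $\hS_c$, the completion being taken at $y$. By Lemma \ref{lleaves}, $Z_0=\emptyset$.

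\begin{lem}\label{lopen}
Suppose that $y\notin Z_c$.
\begin{enumerate}
\item $y\notin Z_{c'}$ for all $c'<c$, and for all $c'$ sufficiently close to $c$.
\item If $c>0$ and $\varepsilon>0$, then $\w^N$ and $\tau^N$ lie in $\hF^{(c-\varepsilon)N}$ for all large $N$.
\end{enumerate}
\end{lem}

\begin{proof}
There are $N$ and $f\in V$ with $\bar f(y)\neq0$ such that $f_{(-1)}\w^N$ is a finite sum of monomials satisfying
\[
\text{depth}+c\cdot(\text{number of factors }\w)>cN .
\]
These inequalities persist when $c$ is decreased to a positive value or is slightly changed. This proves (1).

For (2), fix $J\geq1$. Every $\d^jT$ is nilpotent in $\hS_c$. So there is a constant $C$ such that any product of $C$ of the elements $\d^jT$, $j<J$, vanishes. A monomial of $F_c$-degree $p$ and depth $q$ with fewer than $C$ such factors satisfies $p\leq q+C+q/J$. Hence
\[
\hF_c^p\subset\hF^{q(p)}+\hF_c^{>p},\qquad q(p)=\tfrac{J}{J+1}(p-C).
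\]
The possible degrees form a discrete set, and $\hF_c^{p}\subset\hG^{p/2}$ because $\w\in\m$. Iterating, we obtain $\hF_c^p\subset\hF^{q(p)}$. Both $\w^N$ and $\tau^N$ lie in $\hF_c^{cN}$, so it suffices to take $J$ large.
\end{proof}

\begin{theorem}\label{tlower}
$Z_c=\emptyset$ for every $c<1$. Consequently, for every $y\in X_V$ and $\varepsilon>0$, the vectors $\w^N$ and $\tau^N$ lie in $\hF^{(1-\varepsilon)N}$ for all large $N$.
\end{theorem}

\begin{proof}
The second assertion follows from the first and Lemma \ref{lopen}. Suppose that $Z_{c_1}\neq\emptyset$ for some $c_1<1$. Choose $y$ on a leaf that is open in $Z_{c_1}$, and put
\[
\mu=\inf\{c\mid y\in Z_c\}.
\]
By Lemma \ref{lopen}(1), we have $0<\mu\leq c_1$ and $y\in Z_\mu$. Moreover, near $y$ the set $Z_\mu$ coincides with the leaf through $y$. We will show that $T$ is nilpotent in $\hS_\mu$, which is a contradiction.

\smallskip
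{\bf Step 1.} Each $\bar w_i$ vanishes on the leaf, so some power of it lies in $\mathfrak a_\mu\hR$. Thus $T\bar w_i$ is nilpotent in $\hS_\mu$, and so is $T\,\d^n\bar w_i$ for every $n$.

Call an operator $v_{(-n-1)}$, with $n\geq0$ and $v\in\hF_\mu^q$, a \emph{letter} of degree $q+n$. The degree of a word in letters is the sum of their degrees. Consider the letter $t=\tau_{(-1)}$ of degree $\mu$, and the finite set
\[
\mathcal X=\{(w_i)_{(-n-1)}\mid 0\leq n<2\delta\},
\]
where $(w_i)_{(-n-1)}$ has degree $n$. By the nilpotency just shown, there are $k\geq2$ and $0<\kappa\leq1$ such that
\begin{equation}\label{egain}
t^k\xi_1\cdots\xi_k\1\in\hF_\mu^{\,d+\kappa}\qquad(\xi_1,\dots,\xi_k\in\mathcal X),
\end{equation}
where $d$ is the degree of the word $t^k\xi_1\cdots\xi_k$.

\smallskip
{\bf Step 2.} We claim the following. If a word $W$ of degree $d$ contains at least $kK$ letters $t$ and at least $kK$ letters from $\mathcal X$, then
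\begin{equation}\label{eword}
W\1\in\hF_\mu^{\,d+\kappa K}.
\end{equation}

We use induction on $K$, the case $K=0$ being clear. Move $k$ letters of each kind to the right end of $W$. By \eqref{egain}, we may replace them there by a single letter $v_{(-1)}$ whose degree exceeds their total degree by $\kappa$. By \eqref{ecomm} and Lemma \ref{lfilt}, each commutator produced on the way replaces two letters by a convergent sum of single letters, and raises the degree by at least $1\geq\kappa$. Since $k\geq2$, every resulting word still has at least $k(K-1)$ letters of each kind. This proves \eqref{eword}.

\smallskip
{\bf Step 3.} Choose $0<\varepsilon<\kappa/(2k\delta)$. Since $y\notin Z_c$ for $c<\mu$, Lemma \ref{lopen}(2) gives $\tau^N\in\hF^{(\mu-\varepsilon)N}$ for large $N$. By Proposition \ref{pslice}(5), $\tau^N$ lies in the closed span of monomials $v$ in the $w_i$ of weight $2N$ and depth $p\geq(\mu-\varepsilon)N$.

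If $p\geq N$, then $t^Nv\in\hF_\mu^{\mu N+N}$.

If $p<N$, then $v$ has more than $N/\delta$ factors, by \eqref{ecount}. Fewer than $N/(2\delta)$ of them contribute at least $2\delta$ to the depth. So more than $N/(2\delta)$ of them belong to $\mathcal X$. By \eqref{eword}, $t^Nv$ has $F_\mu$-degree at least
\[
\mu N+(\mu-\varepsilon)N+\kappa\lfloor N/(2k\delta)\rfloor .
\]

For large $N$, both bounds exceed $2\mu N+1$. Hence $\tau^{2N}\in\hF_\mu^{2\mu N+1}$. The class of $\tau$ in $\hS_\mu$ is $T$, so $T^{2N}=0$.
\end{proof}

\subsection{The upper bound}

In the next lemma, $U$ denotes either $V$, with $\tau=\w$, or a slice algebra $V'$ of a quasi-lisse $V$. In the second case all spans are closed spans.

\begin{lem}\label{lupper}
Let $\p\subset U$ be the preimage of a radical Poisson ideal of $R$, respectively of $R'$, that contains $\bar\tau$. Suppose that $\tau^N$ lies in the span of monomials satisfying
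\[
\text{\rm depth}+\tfrac12\,(\text{\rm number of factors from }\p)>N .
\]
Then $\tau_{(1)}b\in\p$ for every even $b\in U$.
\end{lem}

\begin{proof}
Put $|\tau|=1$, $|a|=\frac12$ for the other elements of $\p$, and $|a|=0$ for $a\notin\p$. Since $\tau_{(0)}=\d$, skew-symmetry gives $a_{(0)}\tau\in\d U$. So the hypothesis of Lemma \ref{lfilt} holds with $\gamma=0$, and its proof applies to $U$. Every vector of positive degree lies in $\p$.

Let $b$ be even. Then $b_{(0)}\p\subset\p$ and $b_{(0)}\tau\in\d U$. Hence $b_{(j)}a$ has degree at least $|a|-j$, for all $a$ and all $j\geq0$. By \eqref{ecomm}, it follows that $b_{(n)}$ lowers the degree by at most $n$, for $n\geq0$.

Put $A=b_{(1)}$, $B=\tau_{(-1)}$ and $e=b_{(1)}\tau$. By skew-symmetry, $e\equiv\tau_{(1)}b$ modulo $\d U$. The zero mode of a derivative vanishes, so
\[
[A,B]=(b_{(0)}\tau)_{(0)}+e_{(-1)}=e_{(-1)}=:C.
\]
The operators $A,B,C$ induce operators of degrees $-1,1,0$ on the associated graded space. By \eqref{ecomm}, $[A,C]$ has degree at least $0$ and $[B,C]$ has degree at least $2$. So $C$ commutes with $A$ and $B$ on that space. Since $A\1=0$, we get
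\[
A^N\tau^N\equiv N!\,e^N\pmod\p .
\]
By hypothesis $\tau^N$ has degree greater than $N$, so the left side lies in $\p$. As the ideal is radical, $e\in\p$.
\end{proof}

\begin{theorem}\label{tdepth}
Let $V$ be conical. If $V$ is lisse, then $\ell_N\geq2N-o(N)$. If $V$ is not lisse, then $\ell_N\leq N$ for all $N$. If $V$ is quasi-lisse, then $\ell_N\geq N-o(N)$.
\end{theorem}

\begin{proof}
Suppose that $V$ is lisse, with strong generators of conformal weights in $(0,\Delta]$. We argue as in \cite{GN03}. All derivatives of the generators are nilpotent in $\gr_FV$. So for each $J$ there is a constant $C$ such that $F^p/F^{p+1}$ is spanned by monomials with at most $C+p/J$ factors. Its conformal weights are then at most $p+\Delta(C+p/J)$. The vector $\w^N$ has conformal weight $2N$, and $J$ is arbitrary. This gives the first assertion.

Suppose that $\ell_N>N$ for some $N$. Then $\bar\w$ is nilpotent. Lemma \ref{lupper}, applied to the nilradical, shows that every even element of $R$ of positive conformal weight is nilpotent. So $V$ is lisse.

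Suppose that $V$ is quasi-lisse, and let $y$ be the vertex of the cone $X_V$. Then $\hV=\prod_nV_n$ and $\hF^p\cap V=F^p$. The last assertion follows from Theorem \ref{tlower}.
\end{proof}

This proves Theorem \ref{main3}.

\section{Singularities of associated varieties}

\subsection{Two-dimensional slices}

\begin{prop}\label{ppos}
Let $V$ be quasi-lisse and $y\in X_V$. Let $\bar\p$ be a $D$-stable Poisson prime ideal of $R'$ such that the bracket on $R'/\bar\p$ is non-zero. Then $R'/\bar\p$ has a weight with positive real part.
\end{prop}

\begin{proof}
Suppose not, and let $\p\subset V'$ be the preimage of $\bar\p$. Then $w_i\in\p$ whenever $\operatorname{Re}\delta_i>0$. Also $\tau\in\p$, because $\bar\tau=\bar\w$ is nilpotent.

Choose $0<\varepsilon<1/(2\delta)$ and take $N$ large. By Theorem \ref{tlower} and Proposition \ref{pslice}(5), $\tau^N$ lies in the closed span of monomials in the $w_i$ of weight $2N$ and depth $p\geq(1-\varepsilon)N$. If $p\leq N$, then such a monomial has at least $N/\delta$ factors from $\p$, by \eqref{ecount}. In all cases, therefore, the depth plus half the number of factors from $\p$ exceeds $N$.

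By Lemma \ref{lupper}, $D=0$ on $R'/\bar\p$. The bracket has weight $-1$, so it vanishes on $R'/\bar\p$. This is a contradiction.
\end{proof}

The next lemma belongs to the classical theory of derivations of surface singularities; compare \cite{SW81}.

\begin{lem}\label{lsurf}
Let $B$ be a two-dimensional complete normal local $\C$-algebra with residue field $\C$, equipped with a Poisson bracket that is non-degenerate away from the closed point. Let $D$ be a derivation that preserves the maximal ideal and satisfies \eqref{eweight}. If $D$ has a weight with positive real part, then $B$ is regular or a Kleinian singularity.
\end{lem}

\begin{proof}
The symplectic form $\sigma$ generates the canonical module, so $B$ is Gorenstein. It suffices to prove that $B$ has a rational singularity.

The weights span a finite-dimensional $\Q$-subspace of $\C$ containing $1$. Approximate the real part on this subspace by a $\Q$-linear form with values in $\Q$, and clear denominators. This gives a $\Z$-grading $B=\prod_jB_j$ in which $\sigma$ has positive degree and some element has positive degree. The ring $B^{\gr}=\bigoplus_jB_j$ is a normal domain, finitely generated over the complete local ring $B_0$, and its completion is $B$.

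Choose homogeneous generators of the maximal ideal. If all of them have positive degree, Theorem \ref{tFW} applies.

Otherwise $B_0\neq\C$. Since $\dim B=2$ and the grading is non-trivial, $B_0$ has dimension one, and the degree zero part of the graded fraction field of $B^{\gr}$ is algebraic over the fraction field of $B_0$. By normality these two fields are equal, and $B_0=\C[[t]]$. Each non-zero $B_j$ is then free of rank one over $B_0$. Let $z$ be a homogeneous fraction of least positive degree. Then $B$ is the completion of the algebra spanned by the monomials $t^az^b$ that it contains. So $B$ is a normal toric singularity, and such singularities are rational.
\end{proof}

\subsection{Extension of the symplectic form}

\begin{lem}\label{lext}
Let $Y$ be a normal affine variety. Suppose that an open subset $Y_0$ has only quotient singularities and that $Y\setminus Y_0$ has codimension at least $4$. Then every regular $2$-form $\sigma$ on the smooth locus of $Y$ extends to any resolution.
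\end{lem}

\begin{proof}
The variety $Y_0$ is the coarse space of a smooth Deligne--Mumford stack that agrees with $Y_0$ in codimension one \cite{Vi89}. This is a quotient stack \cite{EHKV01}. By \cite{KV04}, it has a finite flat cover by a smooth variety $Y_0'$. The form $\sigma$ extends to the stack, so its pull-back to $Y_0'$ is regular.

Let $Y'$ be the normalization of $Y$ in the function field of $Y_0'$. It contains $Y_0'$ as the preimage of $Y_0$, so its singular locus has codimension at least $4$. By Theorem \ref{tflenner}, the pull-back of $\sigma$ is regular on any resolution of $Y'$. Choose such a resolution that maps to a given resolution of $Y$. The trace of the pull-back along this map is regular, and it is a non-zero multiple of $\sigma$.
\end{proof}

\begin{theorem}\label{tsymp}
Let $V$ be quasi-lisse, let $\mathcal L$ be a symplectic leaf of $X_V$, and let $Y$ be the normalization of $\overline{\mathcal L}$. Then $Y$ has symplectic singularities.
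\end{theorem}

\begin{proof}
The boundary of $\mathcal L$ is a finite union of leaves, and leaves have even dimension. So the complement of $\mathcal L$ in $Y$ has codimension at least $2$. The symplectic form on $\mathcal L$ and its inverse therefore extend to the smooth locus of $Y$.

Let $Y_0\subset Y$ be the preimage of the union of the leaves of codimension $0$ and $2$ in $\overline{\mathcal L}$. It is open, and its complement has codimension at least $4$. By Lemma \ref{lext}, it suffices to prove that $Y_0$ has quotient singularities.

Let $y$ lie on a leaf of codimension $2$ in $\overline{\mathcal L}$. Near $y$, the variety $\overline{\mathcal L}$ is the union of this leaf and $\mathcal L$. By Lemma \ref{lleaves} and Proposition \ref{pslice}, its completed local ring at $y$ is
\[
(R'/I')[[\bar u_1,\dots,\bar u_{2s}]],
\]
where $I'$ is a $D$-stable radical Poisson ideal. The ring $R'/I'$ has pure dimension two, and its punctured spectrum is regular and symplectic.

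Let $\bar\p$ be a minimal prime over $I'$. It is $D$-stable and Poisson. By Proposition \ref{ppos}, $R'/\bar\p$ has a weight with positive real part. Let $B$ be the normalization of $R'/\bar\p$. The bracket extends to $B$ by normality. The derivation $D$ extends to $B$ by Seidenberg's theorem \cite{Se66}, and it preserves the maximal ideal. By Lemma \ref{lsurf}, $B$ is regular or Kleinian.

The completed local rings of $Y$ at the points over $y$ are the rings $B[[\bar u_1,\dots,\bar u_{2s}]]$. Hence $Y_0$ has quotient singularities.
\end{proof}

Every irreducible component of $X_V$ is the closure of a leaf, so Theorem \ref{main1} follows.

\begin{proof}[Proof of Corollary \ref{main2}]
The coordinate ring of $Y$ is positively graded, and the symplectic form has weight $1$. By Theorem \ref{tsymp}, $Y$ is a conical symplectic variety. Its singularities are canonical, so the smooth locus of a small neighbourhood of the vertex has finite fundamental group \cite{Br21}. By the contracting action, the same holds for the whole smooth locus of $Y$. The leaf $\mathcal L$ is obtained from this locus by removing a closed subset of codimension at least $2$, so $\pi_1(\mathcal L)$ is finite.

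Namikawa \cite{Na16} proved that there are only finitely many conical symplectic varieties of given dimension whose coordinate rings are generated in degrees below a given bound. This gives the last assertion.
\end{proof}

\begin{thebibliography}{EHKV01}
\small
\bibitem[ADS26]{ADS26} D. Adamovi\'c, X. Dai and K. Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.
\bibitem[Ar12]{Ar12} T. Arakawa, A remark on the $C_2$-cofiniteness condition on vertex algebras, Math. Z. 270 (2012).
\bibitem[Ar15]{Ar15} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015), no. 22.
\bibitem[Ar17]{Ar17} T. Arakawa, Associated varieties and Higgs branches (a survey), arXiv:1712.01945.
\bibitem[Ar18]{Ar18} T. Arakawa, Chiral algebras of class $\mathcal S$ and Moore--Tachikawa varieties, arXiv:1811.01577.
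\bibitem[ArK18]{ArK18} T. Arakawa and K. Kawasetsu, Quasi-lisse vertex algebras and modular linear differential equations, Progr. Math. 326, Birkh\"auser, 2018.
\bibitem[AKM23]{AKM23} T. Arakawa, T. Kuwabara and S. M\"oller, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry, preprint, 2023.
\bibitem[AM17]{AM17} T. Arakawa and A. Moreau, Sheets and associated varieties of affine vertex algebras, Adv. Math. 320 (2017).
\bibitem[AM18]{AM18} T. Arakawa and A. Moreau, Joseph ideals and lisse minimal $W$-algebras, J. Inst. Math. Jussieu 17 (2018).
\bibitem[BDK09]{BDK09} A. Barakat, A. De Sole and V. Kac, Poisson vertex algebras in the theory of Hamiltonian equations, Jpn. J. Math. 4 (2009).
\bibitem[Be00]{Be00} A. Beauville, Symplectic singularities, Invent. Math. 139 (2000).
\bibitem[BMR19]{BMR19} C. Beem, C. Meneghelli and L. Rastelli, Free field realizations from the Higgs branch, J. High Energy Phys. (2019), no. 9.
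\bibitem[BR18]{BR18} C. Beem and L. Rastelli, Vertex operator algebras, Higgs branches, and modular differential equations, J. High Energy Phys. (2018), no. 8.
\bibitem[Bel23]{Bel23} G. Bellamy, Coulomb branches have symplectic singularities, Lett. Math. Phys. 113 (2023).
\bibitem[Br21]{Br21} L. Braun, The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. 226 (2021).
\bibitem[BG03]{BG03} K. Brown and I. Gordon, Poisson orders, symplectic reflection algebras and representation theory, J. Reine Angew. Math. 559 (2003).
\bibitem[EHKV01]{EHKV01} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, Brauer groups and quotient stacks, Amer. J. Math. 123 (2001).
\bibitem[Fl81]{Fl81} H. Flenner, Rationale quasihomogene Singularit\"aten, Arch. Math. 36 (1981).
\bibitem[Fl88]{Fl88} H. Flenner, Extendability of differential forms on non-isolated singularities, Invent. Math. 94 (1988).
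\bibitem[GN03]{GN03} M. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite $W$-algebras, Comm. Math. Phys. 238 (2003).
\bibitem[GS88]{GS88} P. Goddard and A. Schwimmer, Factoring out free fermions and superconformal algebras, Phys. Lett. B 214 (1988).
\bibitem[Hi91]{Hi91} V. Hinich, On the singularities of nilpotent orbits, Israel J. Math. 73 (1991).
\bibitem[JS24]{JS24} C. Jiang and J. Song, Associated varieties of simple affine VOAs $L_k(sl_3)$ and $W$-algebras $W_k(sl_3,f)$, arXiv preprint, September 2024.
\bibitem[Ka06]{Ka06} D. Kaledin, Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. 600 (2006).
\bibitem[KV04]{KV04} A. Kresch and A. Vistoli, On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map, Bull. London Math. Soc. 36 (2004).
\bibitem[LS88]{LS88} T. Levasseur and S. P. Smith, Primitive ideals and nilpotent orbits in type $G_2$, J. Algebra 114 (1988).
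\bibitem[Li05]{Li05} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259 (2005).
\bibitem[Lo10]{Lo10} I. Losev, Quantized symplectic actions and $W$-algebras, J. Amer. Math. Soc. 23 (2010).
\bibitem[MR01]{MR01} J. McConnell and J. Robson, Noncommutative Noetherian Rings, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.
\bibitem[Na16]{Na16} Y. Namikawa, A finiteness theorem on symplectic singularities, Compos. Math. 152 (2016).
\bibitem[Pa91]{Pa91} D. Panyushev, Rationality of singularities and the Gorenstein property for nilpotent orbits, Funct. Anal. Appl. 25 (1991).
\bibitem[SW81]{SW81} G. Scheja and H. Wiebe, Zur Chevalley-Zerlegung von Derivationen, Manuscripta Math. 33 (1980/81).
\bibitem[Se66]{Se66} A. Seidenberg, Derivations and integral closure, Pacific J. Math. 16 (1966).
\bibitem[SYZ25]{SYZ25} P. Shan, W. Yan and Q. Zhao, Cyclotomic level maps and associated varieties of simple affine vertex algebras, arXiv:2507.09254.
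\bibitem[SYZ26]{SYZ26} P. Shan, W. Yan and Q. Zhao, Associated varieties of simple affine vertex algebras at rational levels, arXiv:2606.08990.
\bibitem[Vi89]{Vi89} A. Vistoli, Intersection theory on algebraic stacks and on their moduli spaces, Invent. Math. 97 (1989).
\bibitem[Wa83]{Wa83} K. Watanabe, Rational singularities with $k^*$-action, in: Commutative Algebra (Trento, 1981), Dekker, 1983.
\bibitem[Zhu96]{Zhu96} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996).
\end{thebibliography}

\end{document}
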